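\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[totalwidth=17cm, totalheight=25cm]{geometry}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}

\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\dev}{dev}
\DeclareMathOperator{\re}{Re}
\def\<{\langle}
\def\>{\rangle}
\def\C{\mathbb C}
\def\H{\mathbb H}
\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\D{\partial}
\def\eps{\epsilon}
\def\la{\lambda}
\def\Ga{\Gamma}

\title{A note on finitely presented counterexamples to Selberg's Lemma in negative curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent In every dimension $n\ge 8$ we construct Hadamard manifolds of curvature arbitrarily close to $-1$ with finitely presented discrete isometry groups containing elements of all finite orders.
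\end{abstract}

Selberg's Lemma says that finitely generated linear groups in characteristic zero are virtually torsion-free. Answering a question of Margulis \cite{Margulis}, M.~Kapovich \cite{K} showed that this does not extend to variable curvature: For all $n\ge 4$ and $\eps>0$ he found a finitely generated group with unbounded torsion acting discretely on a Hadamard $n$-manifold of curvature in $[-1-\eps,-1]$. His groups are not finitely presented; see Remark \ref{rem:codim}. We show that a finite presentation does not bound the torsion either.

\begin{thm}\label{thm:main}
Let $n\ge 8$ and $\eps>0$. There are a real-analytic Hadamard $n$-manifold $X$ with $-1-\eps\le K_X\le -1$ and a {\bf finitely presented} discrete group $\Ga<\Isom(X)$ which contains every finite cyclic group.
\end{thm}

Here is an outline. We glue the orbifold $X/\Ga$ from infinitely many right-angled polyhedra. The facets of each polyhedron are arranged along a lens space, whose fundamental group appears as an isotropy group inside the polyhedron. The lens spaces are chains of standard blocks, assembled according to the runs of a counter machine. There are finitely many kinds of blocks, and the facets lying over blocks of one kind are glued in a $\Z$-periodic pattern. Morse theory gives finite presentations for these periodic pieces, and van Kampen's theorem then gives one for $\Ga$. The periods of adjacent pieces do not match, which allows the chains to be arbitrarily long.

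\medskip
Groups with infinitely many conjugacy classes of finite subgroups were known before, among finitely generated Kleinian groups \cite{FM} and among finitely presented subgroups of CAT(0) and hyperbolic groups \cite{LN,BCD}. The recently announced non-residually finite hyperbolic group \cite{OAI} yields, by \cite{KW}, a hyperbolic group which is not virtually torsion-free. All these groups have bounded torsion, as does every subgroup of a group acting properly and cocompactly on a CAT(0) space.

Our tools have the following origins. The Morse theory is due to Bestvina and Brady \cite{BB}. We use it with links which are not simply connected, as does Leary \cite{Leary}, and with the states and moves of Jankiewicz, Norin and Wise \cite{JNW}. Our quaternionic states are modeled on those of Battista and Martelli \cite{BM} and of Italiano, Martelli and Migliorini \cite{IMM1,IMM2}. Storing counters as prime exponents goes back to Minsky \cite{Minsky} and Conway \cite{Conway}. Slow deformations of hyperbolic metrics are used as in \cite{GT,FJ}.

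\medskip
Real-analyticity is obtained at the very end by standard Ricci flow smoothing. This step applies to the examples of \cite{K} as well, so the question about analytic metrics raised there has a positive answer for all $n\ge 4$.

One cannot replace ``finitely presented'' by ``of type $F_\infty$'' in Theorem \ref{thm:main}, since groups of type $FP_\infty$ and finite rational cohomological dimension have bounded torsion \cite{Kropholler}. In dimensions $n\le 3$ there are no finitely generated examples; see \cite{K}. We do not know if the bound $n\ge 8$ is optimal: The cases $4\le n\le 7$ are not settled here.

\section{Right-angled configurations of balls}

In the upper half-space model of $\H^8$, two unit hemispheres are orthogonal if their centers are at distance $\sqrt2$, and disjoint if this distance is at least $2$. In this section we choose a set of centers in $\R^7$ and study its combinatorics.

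We identify $\R^4$ with the quaternions and write $(\iota_1,\iota_2,\iota_3)=(i,j,k)$. In this section $(a,b,c)$ always denotes a {\em cyclic} permutation of $(1,2,3)$. Let $Q=\{\pm1,\pm i,\pm j,\pm k\}$. Let $U_0$ and $U_1$ consist of the vectors $\frac12(\pm1\pm i\pm j\pm k)$ with an even and an odd number of minus signs, respectively. Each of $Q,U_0,U_1$ is an orthonormal basis together with its negative, and is invariant under left multiplication by $Q$. Vectors from two different sets have inner product $\pm\frac12$. The conjugation $u\mapsto\bar u$ swaps $U_0$ and $U_1$.

Points $z\in\Z^3$ are called {\em sites}, and $[z]\in\{0,1\}$ is the parity of $z_1+z_2+z_3$. Two sites are {\em neighbors} if they are at distance $1$, and {\em diagonal} if they are at distance $\sqrt2$. Our set of centers is
$$
S=\{(z,u+2l): z\in\Z^3,\ u\in U_{[z]},\ l\in\Z\}\subset\R^3\times\R^4 .
$$
Squared distances in $S$ are even integers. Let $\tilde L$ be the flag complex on $S$ whose edges are the pairs at distance $\sqrt2$. Define
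$$
q(z)=(-1)^{z_1z_3}\,i^{z_1}j^{z_2}k^{z_3},\qquad\text{so that}\qquad q(z+e_a)=(-1)^{z_b}q(z)\iota_a .
$$

\begin{definition}
A {\em state} is an odd function $\tau:U_0\cup U_1\to\{\pm1\}$. The {\em color} of $s=(z,u+2l)$ is the pair $\pm q(z)^{-1}u$, and its {\em sign} is $\tau(s)=(-1)^l\tau(q(z)^{-1}u)$. The state $\tau^s$ is obtained by negating $\tau$ on the color of $s$.
\end{definition}

Adjacent vertices have different colors. For equal $l$ this is clear when the sites are equal or are neighbors; when they are diagonal, the vectors $u$ agree and $q(z')\ne\pm q(z)$. Adjacent vertices with different $l$ remain adjacent if we set $l=0$ in both. Thus
\begin{equation}\label{eq:moves}
\tau^s(s)=-\tau(s),\qquad \tau^s(s')=\tau(s')\ \text{ if $s'$ is adjacent to $s$.}
\end{equation}
Let $\tilde L^\tau\subset\tilde L$ be the full subcomplex on the positive vertices. For $\Theta\subset\R^3$ we let $\tilde L(\Theta)$ and $\tilde L^\tau(\Theta)$ be the full subcomplexes on the vertices with $z\in\Theta$.

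\medskip
Fix $\tau$. The set $\Delta_z=\{u\in U_{[z]}:\tau(q(z)^{-1}u)=1\}$ is an orthonormal basis. We call the half-sum $p_z$ of its elements the {\em pole} of $z$. Then
$$
p_z\in Q\cup U_{1-[z]},\qquad \Delta_z=\{u\in U_{[z]}:\<u,p_z\>>0\},
$$
and $q(z)^{-1}p_z$ depends only on $[z]$. The formula for $q(z+e_a)$ gives:
\begin{itemize}
\item[(P1)] $p_{z+2e_a}=-p_z$.
\item[(P2)] Let $z,w,z',w'$ be consecutive corners of a unit square, with $zw$ parallel to $e_a$ and $wz'$ parallel to $e_b$. Then $p_{z'}=\iota p_z$ and $p_{w'}=\iota p_w$, with the same $\iota\in\{\pm\iota_c\}$.
\item[(P3)] Suppose that $p_w=\eta p_z$, $\eta=\pm1$, for a unit edge $zw$ parallel to $e_a$. Then all poles lie in $Q$, and the two poles of every edge not parallel to $e_a$ are orthogonal. The poles of the translate of $zw$ by $\pm e_b$ differ by the factor $\eta$, and those of its translate by $\pm e_c$ differ by $-\eta$.
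\end{itemize}
The last sentence is (P2), applied to the triples $(a,b,c)$ and $(c,a,b)$. Note that every unit square can be labeled as in (P2), starting from any corner $z$.

In the next two lemmas $B=[0,2]^3$. A {\em layer} of $\tilde L^\tau(B)$ is the full subcomplex on the vertices with a given $l$.

\begin{lemma}\label{lem:layer}
Every layer is simply connected.
\end{lemma}

\begin{proof}
Replacing $\tau$ by $(-1)^l\tau$, we may assume that $l=0$. The vertices over a site $z$ span a simplex, which we identify with $\Delta_z$ and collapse to a point. The remaining edges are {\em rungs}, joining $u\in\Delta_z$ to $v\in\Delta_w$ for neighbors $z,w$ and $\<u,v\>=\frac12$, and {\em diagonals}, joining the two copies of $u\in\Delta_z\cap\Delta_{z'}$ for diagonal $z,z'$.

\smallskip
{\em Step 1: Over each unit edge $zw$ there is a rung, and all these rungs are homotopic.} For $u\in\Delta_z$ let $R_u\subset\Delta_w$ be the set of vertices adjacent to $u$. Then $u=-p_w+\sum_{v\in R_u}v$. In particular,
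\begin{equation}\label{eq:row}
R_u=\emptyset\iff u=-p_w .
\end{equation}
By orthogonality, the symmetric difference of any two of the sets $R_u$ has two elements. If some $R_u$ has at least two elements, it therefore meets every nonempty $R_{u'}$. Since rungs with a common vertex are homotopic, we are done in this case. Otherwise the four sets $R_u$ are distinct singletons, and summing over $u$ gives $p_w=-p_z$. Call edges with $p_w=-p_z$ {\em exceptional}. Over such an edge there are four rungs, joining $u$ to $u-p_z$.

By (P3), an exceptional edge parallel to $e_a$ is one of three exceptional edges $E_n=E_0+ne_b\subset B$, $n=0,1,2$. Their poles are $\pm p,\pm\iota_cp,\pm p$ for some $p\in Q$. The two ends of a rung over $E_n$ have the same projection to the plane spanned by $\iota_ap$ and $\iota_bp$; call it the {\em label} of the rung. Each of the four labels $\frac12(\pm\iota_ap\pm\iota_bp)$ occurs once over each $E_n$.

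Consider the rungs over $E_n$ and $E_{n+1}$ with a given label. Their projections to $\R^4$ are adjacent sides of a square, so they have a common vector. The corresponding diagonal spans a triangle with each of the two rungs. The other sides of these triangles are rungs over edges parallel to $e_b$, which are not exceptional. Hence two labels give homotopic rungs over $E_n$ if and only if they do so over $E_{n+1}$.

Choose $f=\pm e_c$ so that $E_0+f\subset B$. Write $E_n=z_nw_n$ with $z_n=z_0+ne_b$, and put $z_n'=w_n+f$. By (P3), $E_n$ is the only exceptional side of the square between $E_n$ and $E_n+f$. Let $u\in\Delta_{z_n}\cap\Delta_{z_n'}$. As all poles lie in $Q$, \eqref{eq:row} shows that the diagonal given by $u$ spans triangles with vertices over both remaining corners. So the rung over $E_n$ starting at $u$ is homotopic to the path over the other three sides. Consequently, the two labels having positive inner product with $p_{z_n'}$ give homotopic rungs. Since
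$$
p_{z_0'}=\pm\iota_bp,\qquad p_{z_1'}=\pm\iota_ap,\qquad p_{z_2'}=-p_{z_0'},
$$
these three pairs connect all four labels.

\smallskip
{\em Step 2: The loop of rungs around each unit square is null-homotopic.} Label the square as in (P2). Since $p_z\perp p_{z'}$, the set $\Delta_z\cap\Delta_{z'}$ consists of two vectors $u_1,u_2$, and $u_1+u_2=p_z+p_{z'}$. If one of them differs from both $-p_w$ and $-p_{w'}$, then by \eqref{eq:row} two triangles containing its diagonal fill the loop. Otherwise $\{u_1,u_2\}=\{-p_w,-p_{w'}\}$, whence $(1+\iota)(p_z+p_w)=0$. Then $p_w=-p_z\in Q$, contradicting $-p_w\in U_{[z]}$.

\smallskip
{\em Step 3: Each diagonal is homotopic to a path of two rungs.} This follows from \eqref{eq:row}, because $p_w\ne p_{w'}$.

\smallskip
These steps show that the layer is connected, and that its fundamental group is a quotient of that of the 2-skeleton of the unit grid in $B$, which is trivial.
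\end{proof}

\begin{lemma}\label{lem:cube}
The complex $\tilde L^\tau(B)$ is simply connected.
\end{lemma}

\begin{proof}
Only consecutive layers are joined by edges, so it suffices to treat the layers $l=0,1$. Call the edges between them {\em bridges}. Two bridges with a common vertex span a triangle: Otherwise their other ends would differ by some $2e_a$ and have opposite signs. In view of Lemma \ref{lem:layer}, we only have to show that the union of the bridges is nonempty and connected.

Put $A_z=\{u\in\Delta_z:\re u>0\}$. The positive vertices with real coordinate $\frac12$ or $\frac32$ are $(z,u)$ and $(z,2-u)$, where $u\in A_z$. The vertices $(z,u)$ and $(w,2-v)$ are adjacent precisely when
$$
z=w,\ u\ne v,\qquad\text{or}\qquad z,w\text{ are neighbors and }v=\bar u .
$$
This condition defines a graph on the pairs $(z,u)$, $u\in A_z$, and the bridges form its bipartite double cover. It is therefore enough to show that all edges of this graph lie in one component, which contains a triangle.

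We call $|A_z|$ the {\em size} of $z$, and speak of empty sites, singletons and triples. We have $p_z=-1+\sum_{u\in A_z}u$. Hence $|A_z|=2+2\re p_z$, a singleton has $A_z=\{-\bar p_z\}$, and a triple omits exactly $\bar p_z$ from the four possible vectors. The sets $A_z$ and $A_{z+2e_a}$ are complementary. Diagonal sites have distinct sets, whose sizes have the same parity. The even sites of $B$ are its corners and face centers, and their poles form a $Q$-orbit. So one of them has size at least $3$, which gives a triangle.

Say that neighbors $z,w$ are {\em linked} if $u\in A_z$ and $\bar u\in A_w$ for some $u$. Links generate an equivalence relation on the nonempty sites of $B$. It remains to find a class $\mathcal M$ which contains all linked sites and all sites of size $\ge2$. Clearly, a triple is linked to each of its neighbors of size $\ge2$. We need two more facts about a square in $B$ labeled as in (P2).

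\smallskip
(a) {\em If $z$ and $z'$ are triples, they are equivalent.} This is clear unless $w$ and $w'$ are both singletons. If neither singleton is linked to both triples, then $\{-p_w,-p_{w'}\}=\{\bar p_z,\bar p_{z'}\}$, and so $\iota\bar p_z=\pm\bar p_z\iota$. This is impossible, since conjugation by an element of $U_0\cup U_1$ permutes the three imaginary axes cyclically.

\smallskip
(b) {\em If $w$ is a singleton linked to $z$, then either $w'$ is a triple linked to $z$, or all four corners are equivalent and one of $z,z'$ has size $\ge2$.} Indeed, $u=-p_w$ lies in $A_z$, and $p_{w'}=-\iota u$. If $\re(\iota u)<0$, then $w'$ is a triple containing $\bar u$. Otherwise $A_{w'}=\{\overline{\iota u}\}$. Since $\Delta_{z'}=\iota\Delta_z$, we then have $\iota u\in A_{z'}$, so $w'$ is linked to $z'$. If $\iota u\in\Delta_z$, then $A_z\supset\{u,\iota u\}$ and $z$ is linked to $w'$. If $-\iota u\in\Delta_z$, then $A_{z'}\supset\{u,\iota u\}$ and $z'$ is linked to $w$.

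\smallskip
{\em Case 1: The even sites have odd sizes.} The poles of the corner $0$ and of the three nearest face centers are $p,ip,jp,kp$, with $p\in U_1$. The product of their real parts is positive, so an even number of these four sites are triples. Passing to an adjacent corner of $B$ negates two of the four poles, so the same holds at every corner. Hence each corner which is a triple is diagonal to a face center which is a triple. Exactly three face centers are triples, and they are pairwise diagonal. By (a), all even triples lie in one class $\mathcal M$.

Every odd site is the midpoint of two even sites of $B$, one of which is a triple. So $\mathcal M$ contains the odd sites of size $\ge2$. By (b) it contains the linked odd singletons too. As each link has an odd end, we are done.

\smallskip
{\em Case 2: The even sites have even sizes and the odd sites have odd sizes.} Let $\mathcal M$ be the class of the center $w$ of $B$. If $w$ is a triple, $\mathcal M$ contains all nonempty face centers. If $w$ is a singleton, then for each $a$ it is linked to one of the sites $w\pm e_a$, and (b) shows that $\mathcal M$ contains those of $w\pm e_b$ which are nonempty. So the conclusion is the same.

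The midpoint of an edge of $B$ has two face centers as neighbors, not both empty. Hence $\mathcal M$ contains all triples. A nonempty corner has size $\ge2$ and three nonempty neighbors with distinct sets, so it is linked to one of them. Directly or by (b), it is equivalent to a triple or to a face center. Thus $\mathcal M$ contains all nonempty even sites, and each link has an even end.

\smallskip
{\em Case 3: All sizes are even.} Now all poles lie in $Q$. A site is empty when its pole is $-1$, and nonempty neighbors are linked unless their poles are equal and imaginary. By (P3) we can choose $a$ so that the two poles of every edge not parallel to $e_a$ are orthogonal. In each slice $\{z_a=\text{const}\}$ of $B$ no two empty sites are neighbors or diagonal, so its nonempty sites are all equivalent.

To connect consecutive slices, consider the four edges of a unit cube parallel to $e_a$. Their initial poles are pairwise orthogonal, and so are their terminal poles. If each of these edges has orthogonal poles, choose one whose poles are both imaginary. Otherwise, by (P3), two of them have opposite poles, and for one of these two the poles are imaginary. In either case we have found a link.
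\end{proof}

We now pass to more general regions. Let $W$ be a 3-manifold with an immersion $\dev:W\to\R^3$ and the induced flat metric. A {\em box} in $W$ is a subset mapped homeomorphically onto a product of three nondegenerate compact intervals.

\begin{definition}
A {\em box domain} $\Theta\subset W$ is a connected union of finitely many boxes with corners in $\dev^{-1}(4\Z^3)$, such that every nonempty intersection of these boxes is a box, and the closed $20$-neighborhood of $\Theta$ in $W$ is compact.
\end{definition}

Pulling back centers, colors and signs to $W\times\R^4$, we define $\tilde L(\Theta)$ and $\tilde L^\tau(\Theta)$ as before. Let $L(\Theta)$ and $L^\tau(\Theta)$ be their quotients by the translation $u\mapsto u+4$. These are finite flag complexes. Extending the projection to $W$ affinely over simplices, we get a map to the $\ell^\infty$-neighborhood of $\Theta$ of radius $1$, which deformation retracts to $\Theta$. The real coordinate gives a map to $\R/4\Z$.

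\begin{prop}\label{prop:links}
For every box domain $\Theta$ and every state $\tau$, the complexes $L^\tau(\Theta)$ and $L(\Theta)$ are connected, and both maps
$$
\pi_1(L^\tau(\Theta))\to\pi_1(L(\Theta))\to\pi_1(\Theta)\times\Z
$$
are isomorphisms.
\end{prop}

\begin{proof}
Let $\mathcal K$ be either $\tilde L^\tau(\Theta)$ or $\tilde L(\Theta)$. It suffices to show that $\mathcal K$ is connected and that $\pi_1(\mathcal K)\to\pi_1(\Theta)$ is an isomorphism.

Over a cube of the grid $2\Z^3$ the complex $\mathcal K$ is simply connected. For $\tilde L^\tau$ this is Lemma \ref{lem:cube}, since translation by $2e_a$ replaces $\tau$ by $-\tau$. For $\tilde L$ the steps of the same proof are immediate. In a layer, the vertices over a site span a 3-sphere, the rungs over an edge form the graph of a 4-cube, and each diagonal spans triangles on both sides. The bridges form a connected grid, and two bridges at a vertex are joined by one or two triangles.

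Over a cross-section $\{z_a=2m\}$ of a box, $\mathcal K$ is connected: Its layers are connected, and bridges exist because one of two complementary sets $A_z$ has size $\ge2$. By van Kampen's theorem, $\mathcal K$ is simply connected over every box with corners in $4\Z^3$. Let $\mathcal K_0$ be the union of the subcomplexes over the given boxes of $\Theta$. The covers of $\mathcal K_0$ and of $\Theta$ have the same nerve and simply connected nonempty intersections. Hence $\mathcal K_0$ is connected and $\pi_1(\mathcal K_0)\to\pi_1(\Theta)$ is an isomorphism.

It remains to homotope each edge of $\mathcal K$ into $\mathcal K_0$. Suppose its ends lie over $z\ne z'$. Let $w$ be a corner of the unit segment or square spanned by $z,z'$ with the largest number of coordinates divisible by $4$. Every box of $\Theta$ containing $z$ or $z'$ contains $w$. If $w\in\{z,z'\}$, the edge lies in $\mathcal K_0$. Otherwise it joins $(z,u)$ to $(z',u)$ for some $u\in\R^4$. One of the two vertices $(w,u\pm1)$ is positive, and it spans with our edge a triangle whose other sides lie in $\mathcal K_0$.
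\end{proof}

The next lemma will provide box domains of a prescribed homotopy type.

\begin{lemma}\label{lem:boxes}
Let $\Sigma\subset W$ be a closed smooth cooriented surface. There are finitely many arbitrarily small boxes, whose interiors cover $\Sigma$, with the following property. If $\Sigma$ is an outward cooriented boundary component of a compact submanifold $\Omega\subset W$ and the boxes are small enough, then the union of $\Omega$ and the boxes deformation retracts to $\Omega$. This persists under small perturbations of the boxes.
\end{lemma}

\begin{proof}
Let $f$ be the signed distance from $\Sigma$. Take a smooth odd function $\rho$ which vanishes on $[0,\frac14]$ and is positive on $(\frac14,\infty)$. Since $|\nabla f|=1$, the function $f$ strictly decreases along the vector field $\xi=-\sum_a\rho(\D_af)e_a$ near $\Sigma$. For $x\in\Sigma$ and small $\eta>0$ consider the box $x+I_1\times I_2\times I_3$, where $I_a$ equals
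$$
[-100\eta,\eta],\quad[-\eta,\eta],\quad[-\eta,100\eta]\qquad\text{for}\qquad \D_af(x)>\tfrac18,\quad|\D_af(x)|\le\tfrac18,\quad\D_af(x)<-\tfrac18,
$$
respectively. Near this box we have, respectively, $\xi_a\le0$, $\xi_a=0$, $\xi_a\ge0$. So a trajectory can leave the box only through a face at distance $100\eta$ from $x$, and $f<0$ on such faces. Choose finitely many of these boxes. The flow of $\xi$, stopped at $\Sigma$, is the required retraction.
\end{proof}

\section{Chains of tori}

A {\em configuration} is a pair $(x,\nu)$, where $x\in\Z$ is not divisible by $7$ and $\nu\in\{1,2,3,4\}$. We call $x$ its {\em address} and $\nu$ its {\em phase}. Let $a,b,c$ now denote the exponents of $2,3,5$ in $x$. We draw an arrow $(x,\nu)\to(rx,\nu')$ according to the following eight rules.
$$
\begin{array}{c|c|c|c}
\nu\to\nu'&\text{condition}&\text{new exponents}&r\\ \hline
1\to1&a\ge1&(a-1,b,c+6)&5^6/2\\
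1\to2&a=0&(a,b,c)&1\\
2\to2&c\ge1&(a+1,b,c-1)&2/5\\
2\to3&c=0&(a,b,c)&1\\
3\to3&b\ge1&(a,b-1,c+1)&5/3\\
3\to4&b=0&(a,b,c)&1\\
4\to4&c\ge6&(a,b+1,c-6)&3/5^6\\
4\to1&c=0,\ a\ge1,\ b\ge1&(a,b,c)&1
\end{array}
$$
Arrows given by the last rule are {\em twists}. Components of this graph are {\em chains}.

\begin{lemma}\label{lem:machine}
Every chain is a finite directed path. If it has $m$ twists, then the $j$-th twist is immediately followed by at least $6^{j-1}+6^{m-j}$ arrows which are not twists. Every $m\ge1$ occurs.
\end{lemma}

\begin{proof}
By inspection, at most one arrow leaves and at most one arrow enters each configuration. A run inside one phase is finite in both directions, since one exponent decreases and another increases. After a twist with exponents $(a,b,0)$, the four phases end at
$$
(0,b,6a),\qquad(6a,b,0),\qquad(6a,0,b),\qquad(6a,\lfloor b/6\rfloor,b\bmod6).
$$
This takes at least $a+b$ arrows. Another twist follows exactly when $6$ divides $b$, and it has exponents $(6a,b/6,0)$. As $a,b\ge1$ at every twist, chains are finite and are not cycles. Moreover, $a\ge6^{j-1}$ and $b\ge6^{m-j}$ at the $j$-th twist. A chain containing a twist with exponents $(1,6^{m-1},0)$ has exactly $m$ twists.
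\end{proof}

We next turn chains into lens spaces. Put
$$
T=\R^2/\Z^2,\qquad M=\begin{pmatrix}5&2\\2&1\end{pmatrix},\qquad\la=3+2\sqrt2<6 .
$$
The matrix $M$ is symmetric, has eigenvalues $\la^{\pm1}$, and is congruent to the identity mod $2$. A {\em neck} is a copy of $T\times[-1,1]$. There are four {\em model blocks}.
\begin{itemize}
\item The {\em straight} and the {\em twisted} block are copies of $T\times[-1,4]$. The source neck is $T\times[-1,1]$. The target neck is $T\times[2,4]$, identified with the standard neck by $(\xi,\theta)\mapsto(\xi,\theta-3)$ in the straight block and by $(\xi,\theta)\mapsto(M\xi,\theta-3)$ in the twisted block.
\item The {\em initial} and the {\em terminal cap} are solid tori having a neck as a collar of the boundary. The initial cap has boundary $T\times\{1\}$ and meridian $e_1$. The terminal cap has boundary $T\times\{-1\}$ and meridian $M^{-1}e_1$.
\end{itemize}
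Given a chain $\kappa$, take a neck for each configuration, a twisted block for each twist, a straight block for each other arrow, and a cap at each end. Let consecutive blocks overlap in their common neck. We obtain a lens space $Z_\kappa$. If $\kappa$ has $m$ twists, then $\pi_1(Z_\kappa)=\Z^2/\<e_1,M^{-m-1}e_1\>$ is cyclic of order
\begin{equation}\label{eq:order}
d_m=(M^{m+1})_{21}=\frac{\la^{m+1}-\la^{-m-1}}{2\sqrt2}.
\end{equation}

Fix an embedding of $T\times\R$ in $\R^3$ as a neighborhood of the boundary of a solid torus with meridian $e_1$. Puncture each model block at a point outside its necks. The fixed embedding frames the tangent bundle near the necks, and this framing extends over the punctured block. Indeed, up to homotopy the punctured block is obtained from its necks by attaching cells of dimension $\le2$, so only orientations and spin structures have to match. They do match, because $M\in SL(2,\Z)$ is trivial mod $2$ and both meridians are congruent to $e_1$ mod $2$.

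We apply the relative immersion theorem for open manifolds \cite[\S7.2]{EM}: An immersion to $\R^3$ given near a closed subset of a 3-manifold extends to the whole manifold if its framing extends and each complementary component has an exit to infinity. Thus each punctured model block has an immersion to $\R^3$ which agrees with the fixed embedding near its necks. We fix these four immersions. For every $\kappa$ they combine to an immersion $\dev$ of the punctured $Z_\kappa$.

Choose two small concentric balls around each puncture. Let $W_\kappa\subset Z_\kappa$ be the complement of the smaller closed balls. Apply Lemma \ref{lem:boxes} to the two boundary tori of the standard neck and to the spheres bounding the larger balls. We enlarge each neck, and each block minus its larger open ball, by the boxes along its boundary. By adding small interior boxes, we write these enlarged sets as finite unions of boxes. All choices are made in the models, so we may perturb the finitely many model boxes until their faces develop into distinct rational planes. Then nonempty intersections of boxes are boxes.

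Later we will multiply $\dev$ by a large and sufficiently divisible integer $R$, independent of $\kappa$. After this rescaling:
\begin{itemize}
\item The enlarged necks, the enlarged blocks and their union $\Theta_\kappa\subset W_\kappa$ are box domains, and $\pi_1(\Theta_\kappa)\to\pi_1(Z_\kappa)$ is an isomorphism.
\item Consecutive enlarged blocks intersect in an enlarged neck, and other pairs are disjoint.
\item Each subset of $\Theta_\kappa$ of diameter $\le20$ lies in one enlarged block.
\end{itemize}

\section{Cusps over lens spaces}

We will place the centers over $\Theta_\kappa$ on the ideal boundary of an almost hyperbolic orbifold cusp. The construction has to be uniform in $\kappa$, and this is the purpose of the long gaps between twists.

\begin{lemma}\label{lem:embed}
There is an open cube $V\subset\R^3$ centered at $0$ with the following property. For each chain $\kappa$ with $m$ twists there are a cyclic group $G<U(1)^2$ of order $d_m$, acting freely on $\C^2-\{0\}$, and an open embedding
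$$
\Phi:Z_\kappa\times V\to\big((\C^2-\{0\})/G\big)\times\R^2
$$
inducing an isomorphism of fundamental groups. On the product of each model block with $V$, the pull-backs of the Euclidean metric are $C^2$-bounded and positive definite, uniformly over all chains and all occurrences of the block.
\end{lemma}

\begin{proof}
Identify the union of the necks and of the blocks other than caps with $T\times[-1,\ell]$. We use the torus coordinate $\xi$ of the first neck, so the local torus coordinate after $j$ twists is $M^j\xi$. Let $\alpha,\beta$ be the linear forms dual to the basis $e_1,M^{-m-1}e_1$ of $\R^2$. Write $E(t)=\exp(2\pi it)$ and set
$$
G=\{(E(\alpha(\xi)),E(\beta(\xi))):\xi\in\Z^2\}\cong\Z^2/\<e_1,M^{-m-1}e_1\>.
$$
This group acts freely on $\C^2-\{0\}$ because both basis vectors are primitive.

In the local coordinate after $j$ twists, the forms $\la^j\alpha$ and $\la^{m+1-j}\beta$ are dual to the vectors $\la^{-j}M^je_1$ and $\la^{j-m-1}M^{j-m-1}e_1$. These have length $\le1$, and by \eqref{eq:order} they span a parallelogram of area $>\frac13$. Hence, in this coordinate,
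\begin{equation}\label{eq:compact}
(\la^j\alpha,\la^{m-j}\beta)\ \text{ stays in a fixed compact subset of }GL(2,\R).
\end{equation}
Define smooth functions $r_1(\theta),r_2(\theta)$ as follows. Initially $(r_1,r_2)=(1,\la^m)$. Along the $6^{j-1}+6^{m-j}$ straight blocks following the $j$-th twist, away from the first and last of their necks, let $(r_1,r_2)$ pass monotonically from $(\la^{j-1},\la^{m-j+1})$ to $(\la^j,\la^{m-j})$. Elsewhere keep it constant. Since $\la<6$, we can do this with uniform bounds on the derivatives of orders $1,2,3$. Put
$$
\Phi(\xi,\theta,v)=\big((r_1+v_1)E(\alpha(\xi)),\ (r_2+v_2)E(\beta(\xi)),\ \theta,\ v_3\big).
$$
For $|v_i|<\frac12$ this is an embedding into the quotient. The pull-back metric is
$$
4\pi^2(r_1+v_1)^2d\alpha^2+4\pi^2(r_2+v_2)^2d\beta^2+(r_1'd\theta+dv_1)^2+(r_2'd\theta+dv_2)^2+d\theta^2+dv_3^2,
$$
and \eqref{eq:compact} gives the required bounds.

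To extend $\Phi$ over the initial cap, fix a smooth rotationally symmetric disk $D\subset\C\times(-\infty,1]$ whose part with $\theta\ge-1$ is the cylinder $\{|\zeta|=1\}\times[-1,1]$. Identify the cap with $D\times\R/\Z$, where $\xi_1$ is the angular coordinate of $D$ and $\xi_2\in\R/\Z$. Let $(\zeta,\theta)$ denote the point at signed normal distance $v_1$ from a given point of $D$, and put
$$
\Phi=\big(E(\alpha(e_2)\xi_2)\,\zeta,\ (\la^m+v_2)E(\beta(e_2)\xi_2),\ \theta,\ v_3\big).
$$
This agrees with the previous formula on the neck. Since $\beta(e_2)=\pm1/d_m$, it is an embedding once $V$ is small in terms of $D$. The bounds hold because $\alpha(e_2)$ is bounded and $\la^m|\beta(e_2)|$ is bounded away from $0$ and $\infty$. The terminal cap is treated in the same way, with the two complex coordinates interchanged and with the basis $M^{-1}e_1,M^{-1}e_2$ of the last neck. The statement about fundamental groups follows from the definition of $G$.
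\end{proof}

\begin{lemma}\label{lem:metric}
For each $\delta>0$ there is $y_0>0$ such that, for every chain $\kappa$, the orbifold $(\C^2/G\times\R^2)\times\R\times(0,\infty)$ has a complete metric
$$
g=y^{-2}(h_y+dt^2+dy^2)
$$
with sectional curvature in $[-1-\delta,-1+\delta]$. Here $h_y$ are metrics on $\C^2/G\times\R^2$ satisfying $\Phi^*h_y=\dev^*(dz^2)+dv^2$ on $W_\kappa\times\frac12V$ for $y\le y_0$.
\end{lemma}

\begin{proof}
Let $h$ be the Euclidean metric and let $h'=\Phi_*(\dev^*(dz^2)+dv^2)$. Choose a compactly supported smooth function $\psi:Z_\kappa\times V\to[0,1]$ which equals $1$ on $W_\kappa\times\frac12V$, vanishes near the punctures, and is given by a fixed function on each model block. Transport it by $\Phi$ and extend it by zero. Fix a smooth $\phi:\R\to[0,1]$ equal to $1$ on $(-\infty,-2]$ and to $0$ on $[-1,\infty)$. For large $k$ put
$$
h_y=h+\phi(k^{-1}\log y)\,\psi\,(h'-h),\qquad y_0=e^{-2k}.
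$$
The metric $g$ is bilipschitz to the hyperbolic one, hence complete. It is hyperbolic except at points $(x_*,t_*,y_*)$ with $x_*$ in the support of $\psi$ and $y_*\le e^{-k}$.

Near such a point take coordinates $x$ from a fixed finite atlas on the product of the model block with $V$. Substitute $(x,t,y)=(x_*+y_*x',\,t_*+y_*t',\,y_*y')$. The form of $g$ is unchanged. By Lemma \ref{lem:embed}, the coefficient matrix of $h_y$ lies in a fixed compact set of positive definite matrices, and its first and second derivatives in the new coordinates are $O(1/k)$ at our point. Freezing the coefficients of $h_y$ gives a metric of curvature $-1$. So the curvature of $g$ is $-1+O(1/k)$, uniformly in $\kappa$.
\end{proof}

We now multiply the coordinates $\dev,v,t,y$ by $R$, which does not change the form of the hyperbolic metric. Identify $(t,v)$ with the quaternion $t+v_1i+v_2j+v_3k$. For large $R$, independent of $\kappa$, each vertex of $\tilde L(\Theta_\kappa)$ becomes a point of $\{y=0\}$, and $g$ is the standard metric of $\H^8$ on the Euclidean half-ball of radius $10$ around it.

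Remove the open unit half-balls centered at these vertices and divide by $t\mapsto t+4$. We obtain an orbifold polyhedron $P_\kappa$ with totally geodesic facets $F_s$, indexed by the vertices of $L_\kappa=L(\Theta_\kappa)$. All its dihedral angles are right. Its singular locus is disjoint from $\D P_\kappa$ and has isotropy group $G$. Pushing in the $y$-direction shows that its orbifold fundamental group is $G\times\Z$.

For a vertex $s$, let $D_s\subset L_\kappa$ be the set of points at which the barycentric coordinate of $s$ is maximal among all barycentric coordinates.

\begin{lemma}\label{lem:boundary}
There is a homotopy equivalence $L_\kappa\to\D P_\kappa$ which takes $D_s$ into $F_s$ and is determined on each simplex by its vertices. The map $\pi_1(\D P_\kappa)\to\pi_1(P_\kappa)$ is an isomorphism.
\end{lemma}

\begin{proof}
Let $x=\sum\mu_ss$ be a convex combination of the vertices of a simplex. For every center $s'$ we have
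$$
|x-s'|^2\ge1-2\mu_{s'}+\sum\mu_s^2,
$$
with equality if $s'$ belongs to the simplex. So the centers nearest to $x$ are those with maximal $\mu_s$, and they are at distance $<1$. Send $x$ to the point of $\D P_\kappa$ vertically above it. This point lies on $F_s$ exactly when $x\in D_s$.

It follows that a collection of facets meets precisely when the corresponding sets $D_s$ do, namely when the vertices span a simplex. The intersections of facets are convex and those of the sets $D_s$ are cones. Hence our map is a homotopy equivalence. The last assertion follows from Proposition \ref{prop:links} and Lemma \ref{lem:embed}.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}

We begin with $n=8$. The blocks of all chains fall into ten {\em kinds}: one for each of the eight rules, and two for the caps. The {\em address} of a block is the address of its source neck or, for a cap, of its only neck. A block is determined by its kind $\mathsf b$ and its address. Put
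$$
N_0=2\cdot3\cdot5^6\cdot7,\qquad N=N_0^2 .
$$
Which rules leave and enter $(x,\nu)$ depends only on $\nu$ and on $x$ mod $N_0$. Hence the set $J_{\mathsf b}\subset\Z$ of addresses of blocks of kind $\mathsf b$ is invariant under $N_0\Z$.

The subcomplexes over all enlarged blocks of kind $\mathsf b$ are copies of one colored complex $L_{\mathsf b}$. We give each of its vertices $s$ a weight $\omega_{\mathsf b}(s)$. If $\mathsf b$ is a rule with multiplier $r$ and $s$ lies over the enlarged target neck, then $\omega_{\mathsf b}(s)=N/r$. In all other cases $\omega_{\mathsf b}(s)=N$. All weights are positive multiples of $N_0$.

Take a copy $P_{\kappa,\tau}$ of $P_\kappa$ for every chain $\kappa$ and every state $\tau$. A facet of one of these polyhedra is specified by a quadruple $(\mathsf b,x,\tau,s)$, where $x\in J_{\mathsf b}$ and $s$ is a vertex of $L_{\mathsf b}$. We pair the facets by the rule
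\begin{equation}\label{eq:pairing}
(\mathsf b,x,\tau,s)\longleftrightarrow(\mathsf b,\ x+\tau(s)\omega_{\mathsf b}(s),\ \tau^s,\ s).
\end{equation}
By \eqref{eq:moves} this is an involution. A facet over an enlarged neck has two descriptions, but in both of them the rule changes the address of this neck by $\tau(s)N$. So the pairing is well defined. It preserves the kinds of all blocks containing $s$, and hence the configuration of centers within distance $10$ of $s$. Thus paired facets are identical in local coordinates, although their chains may be entirely different further away. We glue them by the identity and call the result $O$.

Every simplex lies over one enlarged block, and by \eqref{eq:moves} the pairings at its vertices commute. So exactly $2^j$ polyhedra, with distinct states, meet along each face of codimension $j$, and they fit together as orthants. Therefore $O$ is a Riemannian orbifold without boundary, with curvature in $[-1-\delta,-1+\delta]$, and each polyhedron embeds in it.

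The orbifold $O$ is complete. Indeed, $\log y$ is a well-defined 1-Lipschitz function on $O$, so $y$ is bounded away from $0$ on the 1-neighborhood of a Cauchy sequence. In such a region, disjoint facets of a polyhedron are a definite distance apart. Hence the closed balls of some fixed radius around the points of the sequence are unions of at most $2^8$ compact pieces.

\begin{lemma}\label{lem:fp}
The orbifold $O$ has finitely many components, and their fundamental groups are finitely presented.
\end{lemma}

\begin{proof}
Glue the complexes $L_\kappa\times\{\tau\}$ along the sets $D_s$ by the rule \eqref{eq:pairing}, and call the result $Y$. The maps of Lemma \ref{lem:boundary} define a map from $Y$ to the union of all facets in $O$. It is a homotopy equivalence, because both spaces are assembled from contractible faces in the same pattern. The orbifold $O$ is obtained from this union by attaching the polyhedra along their boundaries. By Lemma \ref{lem:boundary} and van Kampen's theorem, this changes neither the components nor their fundamental groups. So it suffices to prove the lemma for $Y$.

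For each kind $\mathsf b$, let $Y_{\mathsf b}$ be glued by \eqref{eq:pairing} from copies of $L_{\mathsf b}$ indexed by the pairs $(x,\tau)$, $x\in J_{\mathsf b}$. Define $Y_\nu$ in the same way from the necks of phase $\nu$, with all weights equal to $N$. Every neck lies in exactly two blocks. Hence $Y$ is obtained from $\coprod_{\mathsf b}Y_{\mathsf b}$ by identifying two disjoint subcomplexes, each a copy of $\coprod_\nu Y_\nu$. We claim that each $Y_{\mathsf b}$ and each $Y_\nu$ has finitely many components, with finitely presented fundamental groups. Then $Y$ is homotopy equivalent to a finite graph of spaces with finitely presented vertex and edge groups, and van Kampen's theorem finishes the proof. (The edge maps need not be injective on $\pi_1$ for this.)

To build $Y_{\mathsf b}$, start with the copies having $|x|\le\max\omega_{\mathsf b}$, which form a finite complex. Add the other copies one at a time, in the order of increasing $|x|$. Consider a new copy $(x,\tau)$ with $x>0$. Take a point in it, and let $\sigma$ be the set of vertices $s$ such that this point lies in $D_s$. The copies containing the point have addresses
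$$
x+\sum_{s\in\sigma'}\tau(s)\omega_{\mathsf b}(s),\qquad\sigma'\subset\sigma .
$$
If $\sigma$ has a negative vertex, one of these addresses lies strictly between $0$ and $x$. If not, all the other addresses exceed $x$. So the new copy is attached precisely along
$$
\bigcup_{\tau(s)=-1}D_s,
$$
which deformation retracts to $L_{\mathsf b}^{-\tau}$. For $x<0$ the same holds with $L_{\mathsf b}^{\tau}$. By Proposition \ref{prop:links}, the attaching set is connected and its inclusion in $L_{\mathsf b}$ is an isomorphism on $\pi_1$. Thus no attachment changes the components or their fundamental groups. The same argument applies to $Y_\nu$.
\end{proof}

For every $d$ there is $m\ge1$ with $M^{m+1}\equiv I$ mod $d!$, and then $d!$ divides $d_m$ by \eqref{eq:order}. By Lemma \ref{lem:machine}, $O$ has a point with cyclic isotropy group of order $d_m$. One of the finitely many components of $O$ contains such points for infinitely many $d$. Let $\Ga$ be its fundamental group; it is finitely presented by Lemma \ref{lem:fp}. A complete Riemannian orbifold of nonpositive curvature is developable \cite[p.~603, Theorem 2.15]{BH}. So this component is $X/\Ga$, where $X$ is a Hadamard 8-manifold and $\Ga<\Isom(X)$ is discrete. All isotropy groups embed in $\Ga$, which therefore contains every finite cyclic group.

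For $n>8$ we proceed as in \cite{K} and repeatedly replace $X$ by $\R\times X$ with the metric $dr^2+\cosh^2(r)g_X$. Its sectional curvatures are convex combinations of $-1$ and of the numbers $-1+(K_X+1)/\cosh^2r$; see \cite{BO}. So they remain in $[-1-\delta,-1+\delta]$.

Finally, we make the metric analytic. A complete metric of bounded curvature starts a short-time Ricci flow through complete metrics of bounded curvature \cite{Shi}. This flow is unique \cite{CZ}, hence $\Ga$-invariant. Its upper and lower sectional curvature bounds deteriorate at most linearly in time \cite{Kapovitch}, and at positive times the metric is real-analytic in normal coordinates \cite{Kotschwar}. After a short time we thus have a $\Ga$-invariant analytic metric with curvature in $[-1-2\delta,-1+2\delta]$. Taking $\delta$ small and rescaling, we obtain $-1-\eps\le K_X\le-1$. \qed

\begin{remark}\label{rem:codim}
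The elements of large order in \cite{K} have fixed sets of codimension two. This cannot happen in a finitely presented discrete group $\Ga<\Isom(X)$. Map a Cayley 2-complex $C$ of $\Ga$ equivariantly to $X$. The stabilizers of points in the image have bounded order, so the fixed set $H$ of an element $\gamma$ of large order $d$ misses the image. If $H$ had codimension two, the map $C/\<\gamma\>\to(X-H)/\<\gamma\>\simeq S^1$ would split the epimorphism $\Z\to\Z/d$. The groups $G$ above have fixed sets of codimension four.
\end{remark}

\end{document}
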